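\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\title[Sobolev extensions and Lipschitz connectivity]{Sobolev extensions of Lipschitz mappings characterize Lipschitz connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zimmerman proved that a Lipschitz mapping from a compact subset of $\R^m$ into a Lipschitz $(n-1)$-connected metric space, such as the Heisenberg group $\Hn$, has a $W^{1,p}$ extension for $p<n+1$. We construct an extension with gradient in weak $L^{n+1}$, and we prove the converse of his theorem for all $m$ and $p$: a complete metric space admits such $W^{1,p}$ extensions, with a scale invariant bound, if and only if it is Lipschitz $(\min\{m,\lfloor p\rfloor\}-1)$-connected. As a consequence, every complete quasiconvex space with a quadratic isoperimetric inequality is Lipschitz $1$-connected. This answers a question of Lytchak, Wenger, and Young.
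\end{abstract}

\maketitle

\section{Introduction}

Write $B^k$ for the closed unit ball in $\R^k$ and $S^{k-1}$ for its boundary. A metric space $Y$ is called \emph{Lipschitz $(n-1)$-connected} with constant $\gamma$ if, for $k=1,\dots,n$, each $L$-Lipschitz mapping $S^{k-1}\to Y$ is the restriction of a $\gamma L$-Lipschitz mapping $B^k\to Y$. When $m\le n$, this condition allows one to extend any $L$-Lipschitz mapping from a closed subset of $\R^m$ into $Y$ to a $CL$-Lipschitz mapping on $\R^m$ \cite{Alm,JLS,LS}. The sub-Riemannian Heisenberg group $\Hn$ is Lipschitz $(n-1)$-connected by a theorem of Wenger and Young \cite{WY}. It is not Lipschitz $n$-connected, as Balogh and F\"assler \cite{BF} showed, so Lipschitz extensions need not exist when $m>n$.

Zimmerman \cite[Theorems 1.1 and 1.4]{Z} found that Sobolev extensions exist in every dimension. Suppose $Y$ is Lipschitz $(n-1)$-connected, $Z$ is a compact subset of a bounded domain $\Omega\subset\R^m$, and $1\le p<n+1$. He proved that an $L$-Lipschitz mapping $f:Z\to Y$ has an extension in the Ambrosio--Reshetnyak--Sobolev class $AR^{1,p}(\Omega,Y)$ with a gradient bound $g$ satisfying
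\begin{equation}\label{zim}
\|g\|_{L^p(\Omega)}\le C(m,n,p,\gamma)\,L\,(\diam\Omega)^{m/p}.
\end{equation}
(Definitions are in Section~\ref{sec_sob}.) He also showed that this fails for $Y=\Hn$ and $p=m=n+1$.

Two questions remain. What is true at the exponent $n+1$? And is Lipschitz connectivity needed, given that only a Sobolev extension is asked for? We answer both, beginning with the Heisenberg group. Throughout, $m,n\ge1$, $L>0$, and $Z\neq\emptyset$.

\begin{theorem}\label{heis}
Let $Z$ be a compact subset of a bounded domain $\Omega\subset\R^m$. Every $L$-Lipschitz mapping $f:Z\to\Hn$ has an extension $F=(F_1,\dots,F_{2n+1})$ which belongs to $W^{1,p}(\Omega,\Hn)$ for all $1\le p<n+1$ and satisfies
$$
|\{x\in\Omega\setminus Z:|\nabla F_j(x)|>tL\}|\le Ct^{-(n+1)}|\Omega\setminus Z|
$$
for $t>0$ and $j=1,\dots,2n$. The constant $C$ depends only on $n$.
\end{theorem}

This is a special case of a result in which both the domain and the measure are arbitrary.

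\begin{theorem}\label{weak}
Let $Z$ be a closed subset of a metric space $X$, let $\mu$ be a Borel measure on $X$ with $\mu(X\setminus Z)<\infty$, and let $Y$ be Lipschitz $(n-1)$-connected with constant $\gamma$. Assume either that $Z$ is $D$-doubling or that $Y$ is complete and $D$-doubling. Then every $L$-Lipschitz mapping $f:Z\to Y$ has a Borel extension $F:X\to Y$ with separable image such that
\begin{equation}\label{near}
d(F(x),f(z))\le CL\,d(x,z)\qquad\text{for }x\in X,\ z\in Z.
\end{equation}
Moreover, $F$ has an upper gradient $g$ with $g\le CL$ on $Z$ and
\begin{equation}\label{weaktype}
\mu(\{x\in X\setminus Z:g(x)>tL\})\le Ct^{-(n+1)}\mu(X\setminus Z)\qquad\text{for }t>0.
\end{equation}
Here $C$ depends only on $n$, $\gamma$, and $D$.
\end{theorem}

Subsets of $\R^m$ are doubling, so integrating \eqref{weaktype} gives \eqref{zim} with $|\Omega|$ in place of $(\diam\Omega)^m$.

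Our main result says that the hypothesis on $Y$ is necessary and that the weak type estimate is optimal in the Lorentz scale, for every complete target. Suppose $1<p<\infty$ and $1\le q\le\infty$, or $p=q=1$. We say that $(\R^m,Y)$ has the \emph{$L^{p,q}$ extension property} if there is a constant $A$ such that, whenever $Z$ is a compact subset of a bounded domain $\Omega\subset\R^m$, every $L$-Lipschitz $f:Z\to Y$ has an extension in $AR^{1,1}(\Omega,Y)$ with a gradient bound satisfying
$$
\|g\|_{L^{p,q}(\Omega)}\le AL(\diam\Omega)^{m/p}.
$$
For $q=p$ this is the estimate \eqref{zim}.

\begin{theorem}\label{main}
Let $Y$ be a complete metric space. Put $n=p-1$ if $p$ is an integer and $q=\infty$, and put $n=\lfloor p\rfloor$ otherwise. Then $(\R^m,Y)$ has the $L^{p,q}$ extension property if and only if $Y$ is Lipschitz $(\min\{m,n\}-1)$-connected. In each direction, the constant in the conclusion depends only on $m$, $p$, $q$, and the constant in the hypothesis.
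\end{theorem}

Thus the estimate \eqref{zim} improves itself. If it holds for an integer $p=n$, then it holds for all $p<n+1$. If it holds for $p=m$, then Lipschitz extensions exist. For $m>n$, the pair $(\R^m,\Hn)$ has the $L^{p,q}$ extension property exactly when $p<n+1$ or $(p,q)=(n+1,\infty)$.

Completeness cannot be omitted. The punctured plane is not simply connected, but it has all of these extension properties: a Lipschitz extension into $\R^2$ can be perturbed off $Z$ so that it vanishes only on a null set, and can be redefined there.

The case $m=p=2$ has a geometric consequence. A complete space $Y$ admits a \emph{quadratic isoperimetric inequality} if, for some $\kappa$, every Lipschitz loop of length $\ell$ in $Y$ is the trace of a $W^{1,2}$ disc of area at most $\kappa\ell^2$. This holds in particular if there are Lipschitz discs with this area bound. Lytchak, Wenger, and Young \cite[Section 1]{LWY} raise the question whether such an inequality is equivalent to Lipschitz $1$-connectivity. For locally compact geodesic spaces, they proved that it yields $\alpha$-H\"older extensions for every $\alpha<1$. To our knowledge the question has remained open; see \cite{BWY,VW} for recent work on fillings in metric spaces.

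\begin{corollary}\label{dehn}
A complete metric space is Lipschitz $1$-connected if and only if it is quasiconvex and admits a quadratic isoperimetric inequality.
\end{corollary}

For example, a complete, geodesic, Ahlfors $2$-regular, linearly locally contractible space homeomorphic to $\R^2$ or $S^2$ is Lipschitz $1$-connected. Such spaces admit a quadratic isoperimetric inequality, and their Lipschitz $1$-connectivity was left open in \cite[Section 1.3]{LWY}.

For compact manifold targets, the extension of Sobolev traces was studied by Hardt and Lin \cite{HL} and characterized by Van Schaftingen \cite{VS}. Weak type estimates at the critical exponent were obtained in that setting in \cite{PR,PVS,BVS}. Our proof of Theorem~\ref{weak} combines the nerve construction of \cite{JLS,LS} with a version of the averaging over singular projections used in \cite{HL}. Related uses of nerves and of random parameters appear in \cite{BWY,LN}.

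The necessity in Theorem~\ref{main} needs a different idea. Truncating a Sobolev filling gives a Lipschitz filling with small holes, and we fill the holes repeatedly, as in the H\"older constructions of \cite{LWY}. Done directly, this multiplies the Lipschitz constant at every step. The new ingredient is Proposition~\ref{holes}, which enlarges all the holes at once, regardless of their number, positions, and relative sizes, and so restores the original Lipschitz constant on their boundaries. It uses power diagrams \cite{AHA} and proximal mappings \cite{Mor}. Convex analysis is also used in G\'asp\'ar's recent solution of Laczkovich's Lipschitz mapping problem \cite{Gas}.

Section~\ref{sec_sob} collects definitions and standard facts. Theorems~\ref{weak} and~\ref{heis} are proved in Section~\ref{sec_weak}, together with a version for Sobolev data. Section~\ref{sec_holes} treats Lipschitz fillings with holes. Section~\ref{sec_main} contains the proofs of Theorem~\ref{main} and Corollary~\ref{dehn} and ends with the proof of a topological lemma.

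\section{Sobolev mappings into metric spaces}\label{sec_sob}

Balls $B(x,r)$ are open, and $|E|$ is the Lebesgue measure of $E$. A metric space is \emph{$D$-doubling} if each ball can be covered by $D$ balls of half the radius. It is \emph{quasiconvex} if it is Lipschitz $0$-connected. A Borel function $g:X\to[0,\infty]$ is an \emph{upper gradient} of $F:X\to Y$ if $d(F(x),F(y))\le\int_c g\,ds$ for every rectifiable curve $c$ from $x$ to $y$. We use the convention $0\cdot\infty=0$. The Lorentz quasinorm $\|g\|_{L^{p,q}}$ is the norm of $t\mapsto t\,|\{|g|>t\}|^{1/p}$ in $L^q((0,\infty),dt/t)$.

Let $\Omega\subset\R^m$ be a bounded domain. A measurable, essentially separably valued mapping $F:\Omega\to Y$ is in $AR^{1,p}(\Omega,Y)$ if there is $g\in L^p(\Omega)$ such that, for every $1$-Lipschitz $\phi:Y\to\R$,
$$
\phi\circ F\in W^{1,p}(\Omega)\qquad\text{and}\qquad|\nabla(\phi\circ F)|\le g\quad\text{a.e.}
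$$
We call $g$ a \emph{gradient bound} for $F$. In \cite{Z} the bound is imposed on each partial derivative, which changes $g$ by a factor of at most $\sqrt m$. We write $Mg$ for the centered maximal function of $g$ extended by zero.

The following facts are standard; see \cite{Haj} and \cite[Chapters 7 and 8]{HKST}. They follow from the scalar case by composing with Lipschitz functions. For (b) and (c) one uses the distances to a countable dense subset of the essential image.

\begin{lemma}\label{facts}
Let $F:\Omega\to Y$ be measurable and essentially separably valued, with $d(F,y_0)\in L^p(\Omega)$ for some $y_0\in Y$, and let $0\le g\in L^p(\Omega)$.
\begin{enumerate}
\item[(a)] Suppose that, for each direction and almost every line in that direction, $F$ agrees almost everywhere on the line with a locally absolutely continuous curve of speed at most $g$. Then $F\in AR^{1,p}(\Omega,Y)$ with gradient bound $g$. In particular, this holds if $g$ is an upper gradient of $F$.
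\item[(b)] If $Y$ is complete and $g$ is a gradient bound for $F$, then the condition on lines in (a) holds.
\item[(c)] If $\Omega$ is a ball and $g$ is a gradient bound for $F$, then
$$
d(F(x),F(y))\le C(m)\,|x-y|\,(Mg(x)+Mg(y))
$$
for all $x,y\in\Omega$ outside a null set.
\end{enumerate}
\end{lemma}

We need little about the Heisenberg group beyond its Lipschitz connectivity. With the Carnot--Carath\'eodory metric, $\Hn=\R^{2n+1}$ is complete and doubling, and its first $2n$ coordinates are $1$-Lipschitz. The class $W^{1,p}(\Omega,\Hn)$ consists of the mappings in $W^{1,p}(\Omega,\R^{2n+1})$ whose weak derivative takes values in the horizontal distribution almost everywhere. It contains every bounded mapping in $AR^{1,p}(\Omega,\Hn)$ \cite[Proposition 3.3]{Z}.

\section{Whitney coverings and weak type extensions}\label{sec_weak}

\begin{proof}[Proof of Theorem~\ref{weak}]
Assume first that $Z$ is $D$-doubling. Constants depend only on $n$, $\gamma$, and $D$.

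\emph{The covering.} For $j\in\mathbb Z$ choose a maximal $2^j$-separated set $Z_j\subset Z$. Enumerate the pairs $(2^j,z)$ with $z\in Z_j$ as $(r_i,z_i)$, $i\in\mathbb N$, and put
$$
\varphi_i(x)=\Big(\min\Big\{1,\ \frac{2d(x,Z)}{r_i}-1,\ 4-\frac{d(x,z_i)}{r_i}\Big\}\Big)_+,\qquad O_i=\{\varphi_i>0\}.
$$
The function $\varphi_i$ is $2/r_i$-Lipschitz, and
\begin{equation}\label{whit}
r_i/2<d(x,Z)\le d(x,z_i)<4r_i\qquad\text{for }x\in O_i.
\end{equation}
For each $x\notin Z$ there is an $i$ with $r_i\le d(x,Z)<2r_i$ and $d(x,z_i)<3r_i$, and then $\varphi_i(x)=1$. If $O_i$ meets $O_j$, then $r_i/4\le r_j\le4r_i$ and $d(z_i,z_j)<20r_i$. Hence each $O_i$ meets at most $N=N(D)$ of the sets $O_j$.

\emph{The nerve.} For $T\subset\mathbb N$ write $O_T=\bigcap_{i\in T}O_i$. Let $\Sigma\subset\ell^1$ be the union of the simplices spanned by $\{e_i\}_{i\in T}$, where $O_T\ne\emptyset$ and $T$ has at most $n+1$ elements. The \emph{star} of $e_i$ is the union of the simplices containing $e_i$.

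Suppose $a\in\sigma$ and $b\in\sigma'$, where the simplices $\sigma,\sigma'$ share a vertex $e_i$. The point $\min\{a,b\}+\frac12\|a-b\|e_i$, with the minimum taken coordinatewise, lies in $\sigma\cap\sigma'$ and is within $\|a-b\|$ of both $a$ and $b$. So a mapping which is $K$-Lipschitz on $\sigma$ and on $\sigma'$ is $2K$-Lipschitz on their union.

Set $h(e_i)=f(z_i)$, and extend $h$ over the simplices of dimensions $1,\dots,n$ in turn, using the Lipschitz connectivity of $Y$. In dimensions at least two, the preceding observation controls the Lipschitz constant on the boundary of each simplex. We obtain $h:\Sigma\to Y$ which is $CLr_i$-Lipschitz on the star of $e_i$.

\emph{The extension.} Fix numbers $\xi_i\in[0,1/2]$, to be chosen below. For $x\notin Z$, let $s_1(x)\ge s_2(x)\ge\cdots$ be the numbers $(\varphi_i(x)-\xi_i)_+$ in decreasing order. Note that $s_1\ge1/2$. Define
$$
\tau=s_1-s_{n+2},\qquad b_i=(\varphi_i-\xi_i-s_{n+2})_+,\qquad b=(b_i)_{i\in\mathbb N}\in\ell^1.
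$$
At each point at most $n+1$ of the $b_i$ are nonzero, and the largest equals $\tau\le1$. On $O_i$, both $\tau$ and $b$ are $C/r_i$-Lipschitz. Put $F=f$ on $Z$ and
$$
F=h\big(b/\|b\|\big)\qquad\text{where }\tau>0.
$$
If $\tau(x)=0$, put $F(x)=f(z_i)$ for the least $i$ with $x\in O_i$. Then $F$ is Borel and has separable image. Each $x\notin Z$ lies in some $O_i$ with $d(F(x),f(z_i))\le CLr_i$, so \eqref{whit} gives \eqref{near}.

Suppose $\tau(x)>0$, and choose $i$ with $b_i(x)=\tau(x)$. Near $x$ we have $b_i>\tau(x)/2$, so $b/\|b\|$ takes values in the star of $e_i$ and is $C/(r_i\tau(x))$-Lipschitz. Thus $F$ is $CL/\tau(x)$-Lipschitz near $x$.

For a large enough constant $C_1$, the function equal to $C_1L$ on $Z$ and to $C_1L/\tau$ off $Z$ is an upper gradient $g$ of $F$. Indeed, consider a nonconstant rectifiable curve. If it meets $Z$, use \eqref{near} twice and the bound $g\ge C_1L$. If it misses $Z$ and meets $\{\tau=0\}$, the integral of $g$ is infinite because $\tau$ is locally Lipschitz. In the remaining case, use the local Lipschitz estimate.

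\emph{The choice of the $\xi_i$.} Let $\mathcal T$ consist of the sets $T=\{i_0<\dots<i_{n+1}\}$ with $O_T\neq\emptyset$. Each index belongs to at most $2^N$ of these sets, and each point belongs to at most $2^N$ of the sets $O_T$. For $T\in\mathcal T$, let $\nu_T$ be the image of $\mu|_{O_T}$ under
$$
x\mapsto(\varphi_{i_l}(x)-\varphi_{i_0}(x))_{l=1}^{n+1}\in\R^{n+1},
$$
and put $\eta_T=(\xi_{i_l}-\xi_{i_0})_{l=1}^{n+1}$. We claim that, for some $K=K(n,N)$, the $\xi_i$ can be chosen so that
\begin{equation}\label{maximal}
\nu_T\big(\eta_T+(-r,r)^{n+1}\big)\le Kr^{n+1}\mu(O_T)\qquad\text{for all }r>0
\end{equation}
for every $T\in\mathcal T$.

Regard the $\xi_i$ as independent and uniformly distributed. Then $\eta_T$ has density at most $2^{n+1}$. By the weak type inequality for the maximal function of $\nu_T$, the probability that \eqref{maximal} fails for a given $T$ is at most $C(n)/K$. Now fix $\xi_1,\xi_2,\dots$ one at a time. By Markov's inequality and a union bound, $\xi_i$ can be chosen so that, for each $T$ containing $i$, the conditional probability of failure grows by a factor of at most $2^{N+1}$. Once the $n+2$ variables of $T$ are fixed, this probability is $0$ or $1$, and it is at most $2^{(N+1)(n+2)}C(n)/K$. The claim follows for large $K$.

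If $\tau(x)<r\le1/2$, then $s_{n+2}(x)>0$. The indices of the $n+2$ largest numbers $\varphi_i(x)-\xi_i$ then form a set $T\in\mathcal T$ with $x\in O_T$, and these numbers differ from each other by less than $r$. Hence
$$
\mu(\{\tau<r\})\le Kr^{n+1}\sum_{T\in\mathcal T}\mu(O_T)\le 2^NKr^{n+1}\mu(X\setminus Z).
$$
For $r>1/2$ such a bound is trivial. This proves \eqref{weaktype}.

\emph{Doubling targets.} Finally, let $Y$ be complete and $D$-doubling, and regard it as a closed subset of $\ell^\infty$. Extend $f$ coordinatewise to an $L$-Lipschitz mapping $u:X\to\ell^\infty$, and let $\nu$ be the image of $\mu|_{X\setminus Z}$ under $u$. The case already proved extends the identity of $Y$ to a mapping $R:\ell^\infty\to Y$ with an upper gradient $\rho$. Since $\rho\le C$ on $Y$,
\begin{equation}\label{retract}
\nu(\{\rho>t\})\le Ct^{-(n+1)}\|\nu\|\qquad\text{for }t>0,
\end{equation}
where $\|\nu\|$ is the total mass. Take $F=R\circ u$ and $g=L\,\rho\circ u$.
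\end{proof}

\begin{proof}[Proof of Theorem~\ref{heis}]
Apply Theorem~\ref{weak} with $X=\R^m$, with $\mu$ the Lebesgue measure on $\Omega$, and with the doubling target $\Hn$. The constant depends only on $n$. The extension is bounded on $\Omega$ by \eqref{near}, and $g\in L^p(\Omega)$ for $p<n+1$. By Lemma~\ref{facts}(a) and the facts following it, $F\in W^{1,p}(\Omega,\Hn)$ and $|\nabla F_j|\le g$ almost everywhere for $j\le2n$.
\end{proof}

The freedom in the choice of $\mu$ also lets us treat data that are not Lipschitz.

\begin{corollary}
Let $Y$ be a closed, $D$-doubling subset of a complete metric space $V$, and suppose $Y$ is Lipschitz $(n-1)$-connected with constant $\gamma$. Let $1\le p<n+1$, and let $u\in AR^{1,p}(\Omega,V)$ have gradient bound $g$. Then some $F\in AR^{1,p}(\Omega,Y)$ agrees with $u$ on $u^{-1}(Y)$ and has a gradient bound of $L^p$ norm at most $C(n,p,\gamma,D)\|g\|_{L^p(\Omega)}$.
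\end{corollary}

\begin{proof}
Let $\nu$ be the image of $g^p\,dx$ under $u$. As above, there is $R:V\to Y$ which fixes $Y$ and has an upper gradient $\rho$ satisfying \eqref{retract}. Then
$$
\int_\Omega(\rho\circ u)^pg^p\,dx=\int_V\rho^p\,d\nu\le C\int_\Omega g^p\,dx.
$$
Put $F=R\circ u$. By \eqref{near}, $d(F,y_0)\le Cd(u,y_0)$ for $y_0\in Y$. Applying Lemma~\ref{facts}(b) to $u$ and then Lemma~\ref{facts}(a) to $F$ shows that $(\rho\circ u)g$ is a gradient bound for $F$.
\end{proof}

\section{Lipschitz fillings with holes}\label{sec_holes}

In this section $k\ge2$. We first open finitely many points into balls of prescribed radii. It is essential that the estimates do not depend on how closely the points are spaced.

\begin{lemma}\label{open}
Let $x_1,\dots,x_N\in\R^k$ be distinct, let $\rho_1,\dots,\rho_N>0$, and put $\|\rho\|=(\sum_i\rho_i^k)^{1/k}$. For every $\varepsilon>0$ there are points $y_i$ and an orientation preserving bi-Lipschitz homeomorphism $\Phi$ of $\R^k$ such that $\Phi$ is $2$-Lipschitz, $|\Phi(z)-z|\le144\|\rho\|$ for all $z$, and
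$$
\Phi(B(y_i,\rho_i))\subset B(x_i,\varepsilon)\qquad\text{for }i=1,\dots,N.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: fibers of large volume.} Fix $\beta\ge2$. Let $E$ be the closed ball of radius $s=8\beta\|\rho\|$ about the origin, and put $m_i=|B(0,8\beta\rho_i)|$, so that $\sum m_i=|E|$. Consider the convex function
$$
b\mapsto\int_E\max_i(\xi\cdot x_i-b_i)\,d\xi+\sum_im_ib_i,\qquad b\in\R^N.
$$
It is unchanged when a constant is added to all the $b_i$, and it is coercive on $\{\min_ib_i=0\}$. Let $b$ be a minimizer, and put
$$
w(\xi)=\max_i(\xi\cdot x_i-b_i),\qquad K_i=\{\xi\in E:w(\xi)=\xi\cdot x_i-b_i\}.
$$
The $x_i$ are distinct, so ties in the maximum occur only on a null set. Differentiating in $b_i$ therefore gives $|K_i|=m_i$. (This is the power diagram of \cite{AHA}.)

The function $v(x)=\max_{\xi\in E}(\xi\cdot x-w(\xi))$ is convex and $s$-Lipschitz. We have $v(x_i)=b_i$, and $K_i$ is contained in the subdifferential $\partial v(x_i)$. The proximal mapping $P=(\mathrm{id}+\partial v)^{-1}$ is defined on all of $\R^k$ and is single valued, monotone, and $1$-Lipschitz \cite{Mor}. It satisfies
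$$
|P(z)-z|\le s,\qquad P(x_i+K_i)=\{x_i\}.
$$
In particular, the sets $x_i+K_i$ are pairwise disjoint.

\emph{Step 2: round fibers for most indices.} Go through the indices in order of nonincreasing $\rho_i$. Accept $i$ if $x_i+K_i$ contains a point $y_i$ outside all the balls $B(y_j,2\beta\rho_j)$ with $j$ previously accepted, and reject $i$ otherwise. For rejected $i$, the disjoint sets $x_i+K_i$ are covered by the balls $B(y_j,2\beta\rho_j)$. Comparing volumes gives
\begin{equation}\label{reject}
\sum_{i\text{ rejected}}\rho_i^k\le4^{-k}\|\rho\|^k.
\end{equation}

For accepted $i$, the balls $B(y_i,\beta\rho_i)$ are pairwise disjoint. Let $G$ be the identity outside these balls. On $B(y_i,\beta\rho_i)$, let $G$ be the radial mapping about $y_i$ which sends the radius $t$ to $\frac{\beta}{\beta-1}(t-\rho_i)_+$. Then $P\circ G$ is $\frac{\beta}{\beta-1}$-Lipschitz and moves points by at most $9\beta\|\rho\|$. For each accepted $i$, it is equal to $x_i$ on $B(y_i,\rho_i)$. Like any continuous mapping at bounded distance from the identity, it has degree one and is onto.

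\emph{Step 3: iteration.} Let $\Phi_0$ be the mapping $P\circ G$ obtained from the points $x_i$, the radii $2\rho_i$, and $\beta=4$. Given $\Phi_{j-1}$, keep only the indices rejected at that stage, and replace each of their points by one of its preimages under $\Phi_{j-1}$. The new points are distinct. Let $\Phi_j$ be obtained from these points, the same radii $2\rho_i$, and $\beta=2^{j+2}$. At least one index is accepted each time, so the process ends at some stage $J$.

Since $\prod_{j\ge0}(1-2^{-j-2})\ge1/2$, each composition $\Phi_j\circ\dots\circ\Phi_J$ is $2$-Lipschitz. By \eqref{reject}, the mapping $\Phi_0\circ\dots\circ\Phi_J$ moves points by at most
$$
\sum_{j\ge0}9\cdot2^{j+2}\cdot4^{-j}\cdot2\|\rho\|=144\|\rho\|.
$$
If $i$ is accepted at stage $j$, then $\Phi_0\circ\dots\circ\Phi_j$ equals $x_i$ on a ball of radius $2\rho_i$. The preimage of this ball under the $2$-Lipschitz surjection $\Phi_{j+1}\circ\dots\circ\Phi_J$ contains a ball of radius $\rho_i$. We take its center as the point $y_i$ in the statement.

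Finally, replace each factor $P$ by $(1-t)P+t\,\mathrm{id}$ and each factor $G$ by $(1-t)G+t\,\mathrm{id}$, where $0<t<1$. This preserves the bounds on Lipschitz constants and displacements. The new factors are orientation preserving bi-Lipschitz homeomorphisms, by the monotonicity of $P$ and the explicit form of $G$. Their composition converges uniformly to $\Phi_0\circ\dots\circ\Phi_J$ as $t\to0$, so for small $t$ it is the required $\Phi$.
\end{proof}

The preimage of a ball under $\Phi$ may be long and winding. The next lemma pushes all but one small piece of it onto the boundary sphere. Its proof is given at the end of the paper.

\begin{lemma}\label{degree}
Let $\Phi$ be an orientation preserving bi-Lipschitz homeomorphism of $\R^k$ which is $2$-Lipschitz. Let $B=B(x,r)$ and $U=\Phi^{-1}(B)$, and suppose $\Phi(y)\in B(x,r/2)$. Then there is a $C(k)$-Lipschitz mapping $\Psi:\overline U\to\overline B$ with $\Psi=\Phi$ on $\partial U$ and $\Psi^{-1}(B)\subset B(y,r)$.
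\end{lemma}

\begin{proposition}\label{holes}
There is $C_0=C_0(k)\ge1$ with the following property. Let $\Lambda\ge1$, and let $B_i=B(x_i,r_i)$ be finitely or countably many disjoint balls in $B(0,1/2)$ with
$$
\Lambda\Big(\sum_ir_i^k\Big)^{1/k}\le10^{-4}.
$$
Then there are disjoint balls $B_i'=B(y_i,\Lambda r_i)\subset B^k$ and a $C_0$-Lipschitz mapping $\Theta:B^k\to B^k$ such that
\begin{enumerate}
\item $\Theta$ is the identity on $S^{k-1}$,
\item $\Theta^{-1}(B_i)\subset B_i'$ for every $i$, and
\item $\Theta$ is $C_0/\Lambda$-Lipschitz on each $\overline{B_i'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that the family is finite. Apply Lemma~\ref{open} with $\rho_i=2\Lambda r_i$ and $\varepsilon=\min r_i/2$. The resulting $\Phi$ moves points by less than $1/8$. The sets $U_i=\Phi^{-1}(B_i)$ are disjoint, and
$$
B(y_i,2\Lambda r_i)\subset U_i\subset B(0,5/8).
$$
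On $U_i$, let $\Psi$ be the mapping given by Lemma~\ref{degree} with $y=y_i$. On the rest of $B^k$ put
$$
\Psi(z)=\Phi(z)+\zeta(|z|)(z-\Phi(z)),
$$
where $\zeta$ is $0$ on $[0,3/4]$, is $1$ on $[7/8,1]$, and is affine in between. The pieces agree on their common boundaries, so $\Psi$ is $C(k)$-Lipschitz. It maps $B^k$ to itself and fixes $S^{k-1}$. It also sends $\{|z|\ge3/4\}$ outside $B(0,1/2)$. Therefore $\Psi^{-1}(B_i)\subset B(y_i,r_i)$.

Let $H$ be the identity outside the balls $B(y_i,2\Lambda r_i)$. On each of them, let $H$ be the radial mapping which sends the radii $0,\Lambda r_i,2\Lambda r_i$ to $0,r_i,2\Lambda r_i$ and is affine in the radius in between. Then $H$ is a $2$-Lipschitz homeomorphism, and it maps $B_i'$ onto $B(y_i,r_i)$ by a similarity of ratio $1/\Lambda$. Take $\Theta=\Psi\circ H$.

For an infinite family, apply the finite case to the first $N$ balls. Along a subsequence, the mappings $\Theta_N$ converge uniformly to some $\Theta$, and each center converges to some $y_i$. The limit balls are disjoint, and (1) and (3) pass to the limit. The set $\Theta^{-1}(B_i)$ is open in $\R^k$ and contained in $\overline{B_i'}$, which gives (2).
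\end{proof}

\begin{proposition}\label{iterate}
Let $Y$ be complete, let $\lambda_0\ge1$, and put $\theta_k=(10^4C_0)^{-k}$. Suppose that for every $L>0$ and every $L$-Lipschitz $f:S^{k-1}\to Y$ there are $\lambda\in[1,\lambda_0]$ and disjoint balls $B_i=B(x_i,r_i)\subset B(0,1/2)$ such that
$$
\lambda^k\sum_ir_i^k\le\theta_k
$$
and $f$ has a $\lambda L$-Lipschitz extension $u:B^k\setminus\bigcup_iB_i\to Y$. Then every such $f$ has a $C_0\lambda_0L$-Lipschitz extension to $B^k$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{holes} with $\Lambda=C_0\lambda$. The mapping $u_1=u\circ\Theta$ is defined on $A_1=B^k\setminus\bigcup_iB_i'$, extends $f$, and is $C_0\lambda_0L$-Lipschitz. Each sphere $\partial B_i'$ lies in $A_1$ and has radius at most $1/2$. By (3), $u_1$ is $L$-Lipschitz on each of these spheres.

After a translation and a dilation, we can therefore repeat the construction in every $B_i'$ with the same $L$. Inductively, we obtain sets $A_1\subset A_2\subset\cdots$ and mappings $u_j:A_j\to Y$, each extending the previous one. The set $B^k\setminus A_j$ is a disjoint union of balls of radius at most $2^{-j}$, and $u_j$ is $L$-Lipschitz on the boundary of each of these holes.

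Each $u_j$ is $C_0\lambda_0L$-Lipschitz. Indeed, suppose this holds for $u_j$. Then $u_{j+1}$ satisfies this bound on $A_j$, and also on $A_{j+1}\cap\overline B$ for each hole $B$ of $A_j$. For any other pair of points, cut the segment joining them where it leaves the holes containing its endpoints, and add the estimates.

The union of the $A_j$ is dense in $B^k$, so the completeness of $Y$ finishes the proof.
\end{proof}

To apply this proposition, we need to replace an open set by round holes.

\begin{lemma}\label{round}
Let $Y$ be Lipschitz $(k-2)$-connected with constant $\gamma$, let $O\subset\R^k$ be bounded and open, and let $v:\R^k\setminus O\to Y$ be $L$-Lipschitz. Then there are disjoint balls $B_i\subset O$ such that $v$ has a $C(k,\gamma)L$-Lipschitz extension to $\R^k\setminus\bigcup_iB_i$.
\end{lemma}

\begin{proof}
We use \cite[Lemmas 4.1 and 4.2]{Z}. The set $O$ has a locally finite triangulation by uniformly nondegenerate $k$-simplices $\sigma$ with
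$$
\diam\sigma\le d(\sigma,\R^k\setminus O)\le12\sqrt k\,\diam\sigma.
$$
The mapping $v$ extends to the $(k-1)$-skeleton so that it is $CL$-Lipschitz on each $(k-1)$-simplex and its value at each vertex is its value at a nearest point of $\R^k\setminus O$.

Let $B_\sigma$ be the ball about the barycenter of $\sigma$ whose radius is half the distance to $\partial\sigma$. Extend $v$ to $\sigma\setminus B_\sigma$ so that it is constant along rays from the barycenter. By nondegeneracy, $v$ is $CL$-Lipschitz on $\sigma\setminus B_\sigma$. Comparison with a vertex gives $d(v(x),v(z))\le CL|x-z|$ for $x\in\sigma\setminus B_\sigma$ and $z\notin O$.

Now take two points outside the balls. If the segment between them meets $\R^k\setminus O$, apply the last estimate twice. Otherwise the segment crosses finitely many simplices, and we add the estimates between the points where it enters and leaves them.
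\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{dehn}}\label{sec_main}

Both results follow from the next proposition. For $1\le k\le m$, write points of $\R^m$ as $(x,w)\in\R^k\times\R^{m-k}$, and put
$$
Z_k=\{1/8\le|x|\le2\}\times[-1,2]^{m-k},\qquad\Omega=B(0,3m).
$$
If $f:S^{k-1}\to Y$ is $L$-Lipschitz, then $\hat f(x,w)=f(x/|x|)$ is $8L$-Lipschitz on the compact set $Z_k\subset\Omega$.

\begin{proposition}\label{fill}
Let $Y$ be complete. If $k=1$, let $q=1$. If $k\ge2$, let $1\le q<\infty$ and assume $Y$ is Lipschitz $(k-2)$-connected with constant $\gamma$. Suppose that, for every $L>0$ and every $L$-Lipschitz $f:S^{k-1}\to Y$, the mapping $\hat f$ has an extension $F\in AR^{1,1}(\Omega,Y)$ with a gradient bound satisfying $\|g\|_{L^{k,q}(\Omega)}\le AL$. Then every such $f$ has a $CL$-Lipschitz extension to $B^k$, where $C$ depends only on $m$, $q$, $A$, and $\gamma$.
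\end{proposition}

\begin{proof}
Let $k=1$. By Lemma~\ref{facts}(b) and Fubini's theorem, for some $w\in[0,1]^{m-1}$ the mapping $F(\cdot,w)$ agrees almost everywhere on $[-1,1]$ with a curve of length at most $AL$. This curve joins $f(-1)$ to $f(1)$, and we parametrize it with constant speed.

Let $k\ge2$. We verify the hypothesis of Proposition~\ref{iterate}. We may assume $g\le8L$ on $Z_k$. Balls of radius $1/8$ centered in
$$
Z'=\{1/4\le|x|\le1\}\times[0,1]^{m-k}
$$
lie in $Z_k$, and $\|g\|_{L^1(\Omega)}\le CAL$. Hence $Mg\le t_0L$ on $Z'$ for some $t_0=t_0(m,q,A)\ge1$.

Put $E_t=\{Mg>tL\}$. The maximal operator is bounded on $L^{k,q}(\R^m)$, so
$$
\int_{t_0}^\infty\big(t^k|E_t|\big)^{q/k}\,\frac{dt}t\le CA^q.
$$
Let $\varepsilon>0$. Since $\int^\infty dt/t$ diverges, there is $t_1=t_1(m,q,A,\varepsilon)$ such that
\begin{equation}\label{level}
t^k|E_t|\le\varepsilon\qquad\text{for some }t\in[t_0,t_1].
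\end{equation}

Fix such a $t$. By Lemma~\ref{facts}(c), $F$ is $C(m)tL$-Lipschitz on a subset of full measure of $\Omega\setminus E_t$. As $Y$ is complete, this restriction extends to a $C(m)tL$-Lipschitz mapping $\bar F$ on the closure $X$ of that subset. We have $|\Omega\setminus X|\le|E_t|$. The set $Z'$ misses $E_t$ and is the closure of its interior, so $Z'\subset X$ and $\bar F=\hat f$ on $Z'$.

By Fubini's theorem there is $w\in[0,1]^{m-k}$ for which the open set
$$
O=\{x\in\R^k:|x|<1/4,\ (x,w)\notin X\}
$$
has measure at most $|E_t|$. Put $v(x)=\bar F(x,w)$ on $B^k\setminus O$ and $v(x)=f(x/|x|)$ outside $B^k$. This mapping is $C(m)tL$-Lipschitz. Lemma~\ref{round} gives disjoint balls $B(x_i,r_i)\subset O$ and a $\lambda L$-Lipschitz extension of $v$ to their complement, where $\lambda=C't$ and $C'\ge1$. By \eqref{level},
$$
\lambda^k\sum_ir_i^k\le C''t^k|O|\le C''\varepsilon.
$$
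The constants $C'$ and $C''$ depend only on $m$ and $\gamma$. Choose $\varepsilon=\theta_k/C''$, and apply Proposition~\ref{iterate} with $\lambda_0=C't_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $Y$ is Lipschitz $(\min\{m,n\}-1)$-connected. If $m\le n$, there is a $CL$-Lipschitz extension by the result quoted at the start of the introduction. If $m>n$, Theorem~\ref{weak} and Lemma~\ref{facts}(a) give an extension with
$$
|\{x\in\Omega:g(x)>tL\}|\le|\Omega|\min\{1,Ct^{-(n+1)}\}
$$
for any given bounded domain $\Omega\supset Z$. Either $p<n+1$ or $(p,q)=(n+1,\infty)$, so $\|g\|_{L^{p,q}(\Omega)}\le CL|\Omega|^{1/p}$.

Conversely, assume the $L^{p,q}$ extension property. We apply it to $Z_k\subset\Omega=B(0,3m)$ for $k=1,\dots,\min\{m,n\}$ in turn. If $k<p$, then $L^{p,q}(\Omega)$ embeds in $L^{k,k}(\Omega)$. If $k=p$, then $q<\infty$ by the definition of $n$, and $q=1$ when $k=1$. In both cases, Proposition~\ref{fill} and the preceding steps show that $Y$ is Lipschitz $(k-1)$-connected.
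\end{proof}

For Corollary~\ref{dehn} we convert an area bound into an energy bound. The argument is a version of Morrey's $\varepsilon$-conformality lemma (see \cite{FW}) which keeps the boundary parametrization.

We use the following facts from \cite{LW}; see also \cite[Section 2.2]{LWY}. Let $\mathbb D$ be the open unit disc. A $W^{1,2}$ disc in $Y$ is a mapping $u\in AR^{1,2}(\mathbb D,Y)$. At almost every $z$ it has an approximate metric derivative $s_z$, which is a seminorm on $\R^2$. The function $z\mapsto\max_{|\xi|=1}s_z(\xi)$ is in $L^2$, and $|\nabla(\phi\circ u)(z)\cdot\xi|\le s_z(\xi)$ almost everywhere for each $1$-Lipschitz $\phi$. The area is
$$
\Area(u)=\int_{\mathbb D}\frac{\pi}{|\{s_z\le1\}|}\,dz.
$$

\begin{proof}[Proof of Corollary~\ref{dehn}]
Lipschitz $1$-connected spaces are quasiconvex and are well known to admit a quadratic isoperimetric inequality \cite[Section 1.2]{LWY}. For the converse, we verify the hypothesis of Proposition~\ref{fill} with $m=k=q=2$.

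Rescaling the metric of $Y$, we may assume that $f:S^1\to Y$ is $1$-Lipschitz. Let $u$ be a $W^{1,2}$ disc with trace $f$ and area at most $4\pi^2\kappa$. Put $u(z)=f(z/|z|)$ for $|z|\ge1$. The traces match, so $\phi\circ u\in W^{1,2}_{\rm loc}(\R^2)$ for each Lipschitz $\phi:Y\to\R$.

By John's ellipse theorem, there is a measurable field of quadratic forms $G^0_z$ on $\mathbb D$ with $s_z^2\le G^0_z\le2s_z^2$. (If $s_z$ is degenerate, take $G_z^0=s_z^2$.) Then $\int_{\mathbb D}\sqrt{\det G^0}\le2\Area(u)$. Put $G=G^0+\varepsilon(1+\operatorname{tr}G^0)I$ on $\mathbb D$ and $G=I$ elsewhere. For small $\varepsilon>0$, dominated convergence gives
\begin{equation}\label{area}
\int_{\mathbb D}\sqrt{\det G}\le8\pi^2\kappa+1.
\end{equation}

The field $G$ has bounded eccentricity. The measurable Riemann mapping theorem \cite[Chapter 5]{AIM} gives a quasiconformal homeomorphism $\psi_0$ of the plane such that $D\psi_0^TD\psi_0$ is proportional to $G$ almost everywhere and
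$$
\psi_0(z)=z+\sum_{j\ge1}c_jz^{-j}\qquad\text{for }|z|>1.
$$
By the area theorem, $|c_j|\le1$. Thus $|\psi_0(z)-z|\le(|z|-1)^{-1}$ and $|\psi_0'(z)-1|\le(|z|-1)^{-2}$ for $|z|>1$.

Take a smooth $\zeta:\R^2\to[0,1]$ with $\zeta=1$ for $|z|\le10$, $\zeta=0$ for $|z|\ge20$, and $|\nabla\zeta|\le1/5$. Put $\psi(z)=z+\zeta(z)(\psi_0(z)-z)$. Then $\|D\psi-I\|\le1/2$ for $|z|\ge5$. So $\psi$ is a proper local homeomorphism of the plane, and hence a homeomorphism. It is quasiconformal, it is the identity for $|z|\ge20$, and
\begin{equation}\label{conf}
\|G^{1/2}(D\psi)^{-1}\|^2\det D\psi\le3\sqrt{\det G}\qquad\text{a.e.}
\end{equation}
Indeed, the left side equals $\sqrt{\det G}$ for $|z|<10$. Elsewhere it is the ratio of the singular values of $D\psi$.

Quasiconformal changes of variables in the plane preserve null sets and $W^{1,2}_{\rm loc}$, and the chain rule holds for them \cite[Chapter 3]{AIM}. Hence $\|G^{1/2}(D\psi)^{-1}\|\circ\psi^{-1}$ is a gradient bound for $u\circ\psi^{-1}$ on every ball. The mapping $F(z)=u(\psi^{-1}(160z))$ equals $f(z/|z|)$ for $|z|\ge1/8$. By \eqref{area} and \eqref{conf}, it has a gradient bound $g$ with
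$$
\int_{B(0,6)}g^2\le3\int_{B(0,960)}\sqrt{\det G}\le C(1+\kappa).
$$
Since $Y$ is Lipschitz $0$-connected, Proposition~\ref{fill} applies.
\end{proof}

It remains to prove Lemma~\ref{degree}. The only obstruction to pushing a small cube onto the sphere is a degree, and we move all of these degrees into a single cube.

\begin{proof}[Proof of Lemma~\ref{degree}]
After conjugating by a similarity, we may assume $x=0$ and $r=1$. All constants below depend only on $k$. Tile $\R^k$ by a grid of closed cubes of diameter $1/8$, and let $\mathcal K$ be the finite set of cubes which meet $W=\Phi^{-1}(B(0,1/2))$. These cubes lie in $U$, since $\Phi$ is $2$-Lipschitz. Choose $Q_0\in\mathcal K$ containing $y$. Regard $\mathcal K$ as a graph in which two cubes are adjacent if they share a $(k-1)$-face. This graph is connected because $W$ is open and connected.

We will use the following observation.
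\begin{quote}
$(*)$ A null-homotopic $A$-Lipschitz mapping from the boundary of a cell of the grid into $S^{k-1}$ extends to a $C(A,k)$-Lipschitz mapping of that cell into $S^{k-1}$.
\end{quote}
Indeed, by the Arzel\`a--Ascoli theorem, there are finitely many such mappings so that any other is within $1/2$ of one of them, up to congruence of cells. Fix a Lipschitz extension of each of these, and use the normalized linear homotopy in a collar of the boundary.

On the cubes outside $\mathcal K$ we have $|\Phi|\ge1/2$, and we put $h=\Phi/|\Phi|$. Define $h$ arbitrarily, with values in $S^{k-1}$, at the remaining vertices. As $S^{k-1}$ is $(k-2)$-connected, $(*)$ extends $h$ over the remaining cells of dimensions $1,\dots,k-1$ with Lipschitz constants at most $C$. For $Q\in\mathcal K$, let $d_Q$ be the degree of $h|_{\partial Q}$.

Let $\omega$ be the volume form on $S^{k-1}$ with total mass one, and let $\Pi(z)=z/|z|$. Put $\alpha=\chi(|z|)\,\Pi^*\omega$, where $\chi$ is smooth and nondecreasing, vanishes near $0$, and equals $1$ on $[1/2,\infty)$. Then $d\alpha$ is a nonnegative $k$-form of integral one which vanishes outside $B(0,1/2)$. Stokes' theorem for Lipschitz mappings and a change of variables give
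$$
m_Q:=\int_{\partial Q}\Phi^*\alpha=\int_{\Phi(Q)}d\alpha\ge0,\qquad\sum_{Q\in\mathcal K}m_Q=1.
$$
This is where we use that $\Phi$ is an orientation preserving homeomorphism. The Lipschitz constant of its inverse plays no role.

A \emph{flow} is an antisymmetric real function $a(Q,Q')$ on pairs of adjacent cubes of $\mathcal K$. Its \emph{divergence} at $Q$ is $\sum_{Q'}a(Q,Q')$. Define
$$
a(Q,Q')=\int_{Q\cap Q'}(\Phi^*\alpha-h^*\omega),
$$
where the face is oriented as part of $\partial Q$. Then $|a|\le C$. The integrand vanishes on any face of a cube outside $\mathcal K$, so the divergence of $a$ at $Q$ is $m_Q-d_Q$.

For each $Q\ne Q_0$, add to $a$ a flow of strength $m_Q$ along a simple path from $Q_0$ to $Q$. Since the $m_Q$ are nonnegative and sum to one, the new flow is bounded by $C+1$. Its divergence is $-d_Q$ at $Q\ne Q_0$ and $1-d_{Q_0}$ at $Q_0$.

These divergences are integers. Hence no vertex meets exactly one edge with a nonintegral value, and such edges, if there are any, contain a cycle. Add a constant flow around this cycle, increasing it until one of the values first becomes an integer. Repeating this gives an integer flow $e$ with the same divergence. Each value stays between its original floor and ceiling, so $|e|\le C+2$.

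We now modify $h$ on each face $Q\cap Q'$ between adjacent cubes of $\mathcal K$. First precompose it with the radial mapping of the face which fixes its boundary and collapses the concentric subcube of half the size to its center. Then replace the constant mapping on this subcube by a mapping of degree $e(Q,Q')$ into $S^{k-1}$ with the same constant boundary value. Up to rotations, finitely many such mappings suffice, so the Lipschitz constants stay bounded. The integral of $h^*\omega$ over the face increases by $e(Q,Q')$. Thus $h|_{\partial Q}$ now has degree zero for every $Q\in\mathcal K\setminus\{Q_0\}$.

By Hopf's degree theorem and $(*)$, $h$ extends over each of these cubes with values in $S^{k-1}$. Extend it over $Q_0$ by coning, with values in $B^k$. The resulting mapping $h:\R^k\to B^k$ is $C$-Lipschitz on each cube, and hence on $\R^k$. It equals $\Phi$ on $\partial U$, and $|h|=1$ outside $Q_0\subset B(y,1)$. So $\Psi=h|_{\overline U}$ has the required properties.
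\end{proof}

\end{document}
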